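\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\renewcommand{\div}{\mathop{\mathrm{div}}}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\QED}{\mbox{}\hfill$\Box$}

\begin{document}

\title{Global stability of Oseen vortices with arbitrary circulation
in two-dimensional exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study viscous incompressible flows outside a compact obstacle in the
plane, under the no-slip boundary condition. We prove that the Oseen
vortex attracts all its finite-energy perturbations, with no restriction
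on the circulation or on the size of the perturbation. If the latter also
lies in $L^q$, with $1\le q\le2$, the convergence in energy norm holds at
the rate $o(t^{1/2-1/q})$, provided that for $q=1$ the vortex is centered
at a point determined by the obstacle. We also show that solutions with
arbitrary data in weak $L^2$ stay at bounded energy distance from the
Stokes flow, we identify the basin of attraction of each Oseen vortex in
that space, and we prove that integrable vorticities become Gaussian
in $L^1$.
\end{abstract}

\section{Introduction}\label{sec1}

Throughout this paper $\Omega\subset\R^2$ is a smooth exterior domain: it
is connected, and its complement is the closure of a nonempty bounded open
set with smooth boundary. The velocity $u$ and the pressure $p$ of a fluid
with unit density and viscosity, which fills $\Omega$ and adheres to the
boundary, satisfy
\begin{equation}\label{NS}
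 \partial_tu+(u\cdot\nabla)u=\Delta u-\nabla p,\qquad \div u=0,\qquad
 u|_{\partial\Omega}=0,\qquad u|_{t=0}=u_0 .
\end{equation}
We write $L^p_\sigma(\Omega)$ and $L^{2,\infty}_\sigma(\Omega)$ for the
spaces of solenoidal fields, tangent to the boundary, in $L^p$ and in weak
$L^2$. We denote by $P$ the Leray-Hopf projection, by $A=-P\Delta$ the
Stokes operator, and we set $S(t)=e^{-tA}$.

Solutions with data in $L^2_\sigma(\Omega)$ are global, and their energy
tends to zero \cite{BM}. Flows with nonzero circulation at infinity have
infinite energy. The basic example in the whole plane is the Lamb-Oseen
vortex $\alpha\Theta$, with vorticity $\alpha\Xi$, where $\alpha\in\R$,
$x^\perp=(-x_2,x_1)$, and
\[
 \Theta(x,t)=\frac1{2\pi}\frac{x^\perp}{|x|^2}
 \Bigl(1-e^{-\frac{|x|^2}{4(1+t)}}\Bigr),\qquad
 \Xi(x,t)=\frac1{4\pi(1+t)}\,e^{-\frac{|x|^2}{4(1+t)}} .
\]
After the work of Giga and Kambe \cite{GK} and of Carpio \cite{Ca}, Gallay
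and Wayne \cite{GW} proved that every flow in $\R^2$ with integrable
vorticity converges to one of these vortices. Their argument does not
apply in $\Omega$, where vorticity is created at the boundary.

Let $\Theta_0=\Theta(\cdot,0)$, and let $\chi$ be a smooth radial cut-off
function, equal to $0$ near $\R^2\setminus\Omega$ and to $1$ near
infinity. By a theorem of Kozono and Yamazaki \cite{KY}, the initial data
\begin{equation}\label{init}
 u_0=\alpha\chi\Theta_0+v_0
\end{equation}
generate a unique global solution whenever $\alpha\in\R$ and
$v_0\in L^2_\sigma(\Omega)$. Iftimie, Karch, and Lacave \cite{IKL1,IKL2}
showed that it approaches $\alpha\Theta$ if $\alpha$ is small depending on
$v_0$. Gallay and Maekawa then obtained a threshold which does not depend
on the size of $v_0$.

\begin{thm}\label{GMthm}{\rm\cite{GM}}
Let $1<q<2$ and $\mu=1/q-1/2$. There is $\epsilon(q)>0$ such that, if
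$|\alpha|\le\epsilon(q)$ and $v_0\in L^2_\sigma(\Omega)\cap L^q(\Omega)^2$,
then as $t\to\infty$
\begin{equation}\label{conv}
 \|u(t)-\alpha\Theta(t)\|_{L^2(\Omega)}
 +t^{1/2}\|\nabla u(t)-\alpha\nabla\Theta(t)\|_{L^2(\Omega)}=\OO(t^{-\mu}).
\end{equation}
\end{thm}

Maekawa \cite{Mae} later proved the stability of small solutions in
$L^{2,\infty}$ under large perturbations, which covers the case $q=2$ for
small $\alpha$. Gallay \cite{Ga2} obtained the convergence of the vorticity
in $L^1$, for small $\alpha$ and localized data, and expressed the belief
that the restriction on $\alpha$ is only technical. To our knowledge,
that restriction is present in all available results for exterior domains.
(For a different problem, the evolution of a point vortex in a half-plane,
large circulations were recently treated in \cite{DG}.)

Our main result removes the smallness assumption and includes both
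endpoints $q=1$ and $q=2$. It involves the unique point $x_\Omega\in\R^2$
for which the stationary Stokes system in $\Omega$ has a solution $Z$ with
\begin{equation}\label{center}
 Z|_{\partial\Omega}=0,\qquad
 Z(x)=(x-x_\Omega)^\perp+\OO(|x|^{-1})\quad\hbox{as }|x|\to\infty ,
\end{equation}
see Lemma~\ref{centerlem}. If the obstacle has a center of symmetry, that
point is $x_\Omega$.

\begin{thm}\label{main}
Let $\alpha\in\R$, $q\in[1,2]$, and $\mu=1/q-1/2$. Let $u_0$ be given by
\eqref{init}, where $v_0\in L^2_\sigma(\Omega)\cap L^q(\Omega)^2$ or, more
generally, $v_0=Pf$ with $f\in L^2(\Omega)^2\cap L^q(\Omega)^2$. Then, as
$t\to\infty$,
\begin{align}\label{main1}
 \|u(t)-\alpha\Theta(\cdot-x_\Omega,t)\|_{L^2(\Omega)}&=o(t^{-\mu}),\\
 \label{main2}
 t^{1/2}\|\nabla u(t)-\alpha\nabla\Theta(\cdot-x_\Omega,t)\|_{L^2(\Omega)}
 &=o(t^{-\mu})+\OO(t^{-1/2}).
\end{align}
In particular \eqref{conv} holds for all $\alpha\in\R$ and all $q\in[1,2]$,
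with $o(t^{-\mu})$ on the right if $q>1$.
\end{thm}

Translating the vortex modifies the left-hand side of \eqref{conv} by
$\OO(t^{-1/2})$, so the center matters only when $q=1$. In that case, since
$\|b\cdot\nabla\Theta(t)\|_{L^2(\R^2)}^2=|b|^2/(16\pi(1+t))$ for
$b\in\R^2$, we obtain
\[
 \lim_{t\to\infty}t^{1/2}\|u(t)-\alpha\Theta(t)\|_{L^2(\Omega)}
 =\frac{|\alpha|\,|x_\Omega|}{4\sqrt\pi}.
\]
The rate $t^{-1/2}$ in \eqref{conv} is thus optimal, even for $v_0=0$. In
the whole plane the center of vorticity is conserved, whereas here the final
position of the vortex is selected by the obstacle. The case $q=1$ includes
all $v_0\in L^2_\sigma(\Omega)$ whose vorticity has bounded support, because
such a field is a gradient outside a large disk.

The proof starts from an a priori estimate which is valid for all
$u_0\in L^{2,\infty}_\sigma(\Omega)$. Set $H=L^2_\sigma(\Omega)$ and
$V=H\cap H^1_0(\Omega)^2$. By a {\em solution} of \eqref{NS} we mean a field
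$u(t)=S(t)u_0+w(t)$ such that $w\in L^\infty(0,T;H)\cap L^2(s,T;V)$ whenever
$0<s<T<\infty$,
\begin{equation}\label{weak}
 \frac{\D}{\D t}\la w,\varphi\ra+\la\nabla w,\nabla\varphi\ra
 =\la u\otimes u,\nabla\varphi\ra\qquad\hbox{for all }\varphi\in V,
\end{equation}
and $w(t)\rightharpoonup0$ in $H$ as $t\to0$.

\begin{thm}\label{bound}
For every $u_0\in L^{2,\infty}_\sigma(\Omega)$, system \eqref{NS} has a
solution. Any solution satisfies
\begin{equation}\label{unif}
 \sup_{t>0}\|u(t)-S(t)u_0\|_{L^2(\Omega)}\le
 C_\Omega\bigl(\|u_0\|_{L^{2,\infty}}+\|u_0\|_{L^{2,\infty}}^2\bigr),
\end{equation}
and is therefore bounded in $L^{2,\infty}$ for all times. If
\begin{equation}\label{KYcond}
 \limsup_{h\to\infty}\,h\,\bigl|\{|u_0|>h\}\bigr|^{1/2}<\epsilon
\end{equation}
for a small $\epsilon=\epsilon(\Omega)$, the solution is unique and is the
one constructed in {\rm\cite{KY}}.
\end{thm}

Boundedness in $L^{2,\infty}$ was left open in \cite{GM,Ga2}. We do not
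claim uniqueness without \eqref{KYcond}. In the whole plane, solutions with
large self-similar or discretely self-similar data were recently constructed
in \cite{AGKR,GLX1,GLX2}. The next result says that an Oseen vortex has the
same basin of attraction for the Navier-Stokes and the Stokes equations.

\begin{thm}\label{basin}
Let $\alpha\in\R$, and let $u$ be a solution with data
$u_0\in L^{2,\infty}_\sigma(\Omega)$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $t^{1/4}\|S(t)u_0-\alpha\Theta(t)\|_{L^4(\Omega)}\to0$ as
$t\to\infty$;
\item[\rm(ii)] $t^{\frac12-\frac1p}\|u(t)-\alpha\Theta(t)\|_{L^p(\Omega)}\to0$
as $t\to\infty$, for all $p\in(2,\infty)$.
\end{itemize}
They imply that $\|u(t)-S(t)u_0\|_{L^2(\Omega)}\to0$. They hold if $u_0$ is
given by \eqref{init} with $v_0$ in the closure of $L^2_\sigma(\Omega)$ in
$L^{2,\infty}_\sigma(\Omega)$.
\end{thm}

As a consequence we obtain, in the Appendix, an exterior version of the
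theorem of Gallay and Wayne.

\begin{prop}\label{vorticity}
Assume that $u_0\in L^{2,\infty}_\sigma(\Omega)$, extended by zero, has
vorticity $\omega_0\in L^1(\R^2)$, and let $\alpha=\int\omega_0\dd x$. Then
the solution is unique, it satisfies {\rm(ii)}, and
$\|\curl u(t)-\alpha\Xi(t)\|_{L^1(\Omega)}\to0$ as $t\to\infty$.
\end{prop}

Section~\ref{sec2} contains preliminary material. In Section~\ref{sec3} we
prove Theorem~\ref{bound}. We first extend the logarithmic energy estimate
of \cite{GM} to data in $L^{2,\infty}$, by a splitting in the manner of
Calder\'on \cite{Cal,BSS}. We then combine it with a bound on $w$ in
$\dot H^{-1}$, in the spirit of the decay arguments of \cite{Sch,BM}. The new
observation is that an energy of large size $M$ must have been present during
a logarithmic time of order $M$, and this requires a dissipation of order
$M^{3/2}$, more than is available. Once the energy is bounded, we can use the
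rescaling method of \cite{Ca}. The obstacle shrinks to a point and
disappears in the limit, as in \cite{ILN}. The limits are identified in
Section~\ref{sec4}: we show that their vorticity is localized, so that the
results of \cite{GW} apply. Theorems~\ref{basin} and \ref{main} are then
proved in Sections~\ref{sec5} and \ref{sec6}. As these last steps use
compactness, they give no explicit constants.

\section{The truncated Oseen vortex and the Stokes semigroup}\label{sec2}

We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$, and
$\|f\|_{2,\infty}=\sup_{h>0}h|\{|f|>h\}|^{1/2}$. Functions on $\Omega$ are
extended by zero, and $B_R$ is the open disk of radius $R$ centered at the
origin. Constants may depend on $\Omega$. We recall that $V=D(A^{1/2})$, and
that $\|A^{1/2}\varphi\|=\|\nabla\varphi\|$ and
$\|\varphi\|_4^2\le C\|\varphi\|\|\nabla\varphi\|$ for $\varphi\in V$, see
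\cite{Sohr}.

Fix $\rho\ge1$ with $\R^2\setminus\Omega\subset B_\rho$. Changing $\chi$ adds
a smooth compactly supported field to $v_0$, so we may assume that $\chi=0$
on $B_\rho$ and $\chi=1$ outside $B_{2\rho}$. As in \cite{GM}, let
$u^\chi=\chi\Theta$ and $R^\chi=\Delta u^\chi-\partial_tu^\chi$. Both fields
are solenoidal, and $R^\chi$ is supported in $\{\rho\le|x|\le2\rho\}$. On
$B_{2\rho}$ we have $\Theta=x^\perp/(8\pi(1+t))+\OO((1+t)^{-2})$, and this
expansion can be differentiated. Hence
\begin{equation}\label{Rchi}
 \|u^\chi-\Theta\|_{W^{1,p}}\le\frac{C}{1+t},\qquad
 \Bigl|R^\chi-\frac{\Delta(\chi x^\perp)}{8\pi(1+t)}\Bigr|
 +|\partial_tR^\chi|\le\frac{C}{(1+t)^2},
\end{equation}
for $1\le p\le\infty$. By scaling, $\|\Theta\|_p\le C_p(1+t)^{1/p-1/2}$ for
$p>2$ and $\|\nabla u^\chi\|_4\le C(1+t)^{-3/4}$. The fields
$(u^\chi\cdot\nabla)u^\chi$ and $(\Theta\cdot\nabla)\Theta$ are gradients,
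and so are their derivatives. Thus, for all solenoidal
$\varphi\in H^1(\R^2)^2$,
\begin{equation}\label{cancel}
 \la u^\chi\otimes u^\chi,\nabla\varphi\ra
 =\la\Theta\otimes\Theta,\nabla\varphi\ra
 =\la\Theta\otimes\partial_j\Theta+\partial_j\Theta\otimes\Theta,
 \nabla\varphi\ra=0 .
\end{equation}

We use the following known properties of the Stokes semigroup.

\begin{prop}\label{Stokes}{\rm\cite{BV,DS1,DS2,KY,MS}}
Let $1<q<\infty$. The projection $P$ is bounded on $L^q$ and on
$L^{2,\infty}$, and $S(t)$ is a bounded analytic semigroup on
$L^q_\sigma(\Omega)$. For $f\in L^q_\sigma(\Omega)$ and $t>0$,
\[
 \|S(t)f\|_p\le Ct^{\frac1p-\frac1q}\|f\|_q\quad(q\le p\le\infty),\qquad
 \|\nabla S(t)f\|_p\le Ct^{\frac1p-\frac1q-\frac12}\|f\|_q\quad(q\le p\le2).
\]
For $t\le1$ the second bound holds whenever $q\le p<\infty$. For
$f\in L^{2,\infty}_\sigma(\Omega)$ and $2<p<\infty$, we have
$\|S(t)f\|_{2,\infty}+t^{1/2-1/p}\|S(t)f\|_p\le C\|f\|_{2,\infty}$.
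\end{prop}

If $G\in L^2(\Omega)^4$, we denote by $P\div G$ the functional
$\varphi\mapsto-\la G,\nabla\varphi\ra$ on $V$. It equals $A^{1/2}g$ for some
$g\in H$ with $\|g\|\le\|G\|$. Proposition~\ref{Stokes} and the spectral
theorem give
\begin{equation}\label{Sdiv}
 \|S(t)P\div G\|_p\le Ct^{\frac1p-1}\|G\|\quad(2\le p<\infty),\qquad
 \lim_{t\to\infty}t^{1/2}\|S(t)P\div G\|=0 .
\end{equation}
If $G\in L^1(0,\infty;L^2)$ and $\|G(s)\|=\OO(s^{-5/4})$ as $s\to\infty$, we
deduce that
\begin{equation}\label{forcing}
 \Bigl\|\int_0^tS(t-s)P\div G(s)\dd s\Bigr\|=o(t^{-1/2}),
\end{equation}
by dominated convergence on $(0,t/2)$ and a direct estimate on $(t/2,t)$. By
Poincar\'e's inequality, if $f\in L^2(\Omega)^2$ is supported in $B_R$, then
$Pf=P\div G$ for some $G$ with $\|G\|\le C_R\|f\|$. This applies in
particular to $R^\chi$.

Given a solution $u$, we always write $U(t)=S(t)u_0$ and $w=u-U$. For $t>0$,
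$U$ is a smooth function of time with values in $W^{2,p}(\Omega)$,
$2<p<\infty$. So \eqref{weak} is a two-dimensional Navier-Stokes system with
regular lower order terms, and the classical theory applies on positive
times. Namely, $w$ satisfies the energy equality, it is determined on
$[s,\infty)$ by $w(s)$, it belongs to $C^0((0,\infty);D(A))$, and $u$ is
smooth in $\Omega$. In particular $u\in C^0((0,\infty);W^{1,p})$ for
$2<p<\infty$, and
\begin{equation}\label{duhamel}
 u(t)=S(t-s)u(s)-\int_s^tS(t-r)P\div(u\otimes u)(r)\dd r,\qquad0<s<t .
\end{equation}
The same formula holds with $w(t),w(s)$ in place of $u(t),u(s)$. By
\eqref{Sdiv}, the quantity $m(t)=\sup_{[s,t]}\|u\|_4$ satisfies
$m\le C\|u(s)\|_4+C(t-s)^{1/4}m^2$. By continuity, there is $c_0>0$ such that
\begin{equation}\label{L4}
 (t-s)\|u(s)\|_4^4\le c_0\quad\Longrightarrow\quad
 \|u(t)\|_4\le C\|u(s)\|_4 .
\end{equation}

\section{A uniform energy estimate}\label{sec3}

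Let $u$ be a solution, and let $K>0$ be such that
\begin{equation}\label{Kdef}
 \|U(t)\|_{2,\infty}\le K,\qquad\|U(t)\|_4\le Kt^{-1/4},\qquad t>0 .
\end{equation}
Any $K>C\|u_0\|_{2,\infty}$ will do. In this section the constants depend
only on $\Omega$. We begin with a version of the logarithmic energy estimate
of \cite[Section~4]{GM}.

\begin{lem}\label{loglem}
There is $C_1\ge1$ such that, for $0<s<t$,
\begin{equation}\label{log}
 \|w(t)\|^2+\int_s^t\|\nabla w\|^2\dd r\le
 C_1\Bigl(\|w(s)\|^2+K^2\log\frac ts+K^2+K^4\Bigr).
\end{equation}
\end{lem}

\noindent{\bf Proof.} Set $f=U(s)$, $h=K(1+K^2)^{-1}t^{-1/2}$, and
$h'=Ks^{-1/2}>h$. By \eqref{Kdef},
\[
 \int_{|f|\le h}|f|^4\le2K^2h^2,\qquad
 \int_{h<|f|\le h'}|f|^2\le K^2+2K^2\log\frac{h'}h,\qquad
 \int_{|f|>h'}|f|^2\le\frac{\|f\|_4^4}{h'^2}\le K^2 .
\]
Write $f=a+b$, with $a=P(f{\bf1}_{|f|>h})$ and $b=P(f{\bf1}_{|f|\le h})$, and
let $B(r)=S(r-s)b$. Then
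\[
 \|a\|^2\le CK^2\Bigl(1+K^2+\log\frac ts\Bigr),\qquad
 \int_s^t\|B\|_4^4\dd r\le CtK^2h^2\le C\min(1,K^4).
\]
The field $\tilde w(r)=u(r)-B(r)=w(r)+S(r-s)a$ also satisfies \eqref{weak}.
Since $\la(u\cdot\nabla)\tilde w,\tilde w\ra=0$,
\[
 \frac12\frac{\D}{\D r}\|\tilde w\|^2+\|\nabla\tilde w\|^2
 =\la(u\cdot\nabla)\tilde w,B\ra
 \le\|\nabla\tilde w\|\,\|B\|_4\bigl(\|\tilde w\|_4+\|B\|_4\bigr)
 \le\frac12\|\nabla\tilde w\|^2+C\|B\|_4^4\bigl(1+\|\tilde w\|^2\bigr).
\]
Gronwall's lemma bounds $\|\tilde w(t)\|^2+\int_s^t\|\nabla\tilde w\|^2$ by
$C(\|w(s)\|^2+\|a\|^2+K^4)$. The same quantity for $S(r-s)a$ is at most
$\|a\|^2$, and \eqref{log} follows. \QED

\medskip
We now remove the logarithm.

\begin{prop}\label{unifprop}
For all $t>0$ and $\varphi\in V$,
\begin{gather}\label{unif1}
 \|w(t)\|^2+\int_{t/2}^t\|\nabla w\|^2\dd s
 +t^{-1/2}\int_0^t\|u\|_4^2\dd s\le C(K^2+K^4),\\ \label{neg}
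 |\la w(t),\varphi\ra|\le\|\nabla\varphi\|\int_0^t\|u\|_4^2\dd s .
\end{gather}
Moreover \eqref{duhamel} holds with $s=0$.
\end{prop}

\noindent{\bf Proof.} Fix $T>0$ and let $M=\sup_{(0,T]}\|w\|^2$, which is
finite. Applying \eqref{log} and the Cauchy-Schwarz inequality on dyadic
intervals, we get for $s\le T$
\begin{equation}\label{dyadic}
 \int_0^s\|\nabla w\|\dd r\le C(M+K^2+K^4)^{1/2}s^{1/2},\qquad
 \int_0^s\|u\|_4^2\dd r\le4K^2s^{1/2}+CM^{1/2}\int_0^s\|\nabla w\|\dd r .
\end{equation}
We can thus let $s\to0$ in Duhamel's formula for $w$. This gives \eqref{neg},
because $\|\nabla S(r)\varphi\|\le\|\nabla\varphi\|$. In view of \eqref{log}
and \eqref{dyadic}, it remains to prove that $M\le C(K^2+K^4)$.

We may assume that $M\ge8C_1(K^2+K^4)$, so that $\ell:=M/(8C_1K^2)\ge1$.
Choose $t\le T$ with $\|w(t)\|^2\ge M/2$, and set $s_0=e^{-\ell}t$ and
$I=[s_0,t]$. For $s\in I$, the right-hand side of \eqref{log} is at most
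$C_1\|w(s)\|^2+M/4$. Therefore
\begin{equation}\label{plateau}
 \|w(s)\|^2\ge\frac M{4C_1}\quad\hbox{for all }s\in I,\qquad
 \int_I\|\nabla w\|^2\dd s\le2C_1M .
\end{equation}
Let $g(s)=s^{-1}\int_0^s\|\nabla w\|\dd r$. Using \eqref{dyadic} for the
integral over $(0,s_0)$ and Hardy's inequality for the integral over
$(s_0,s)$, we find $\|g\|_{L^2(I)}\le CM^{1/2}$. On the other hand,
\eqref{neg} with $\varphi=w(s)$ and \eqref{dyadic} give
\[
 s^{-1}\|w(s)\|^2\le\|\nabla w(s)\|\bigl(4K^2s^{-1/2}+CM^{1/2}g(s)\bigr).
\]
Integrating over $I$ and using \eqref{plateau}, we obtain
$\ell M\le CK^2(\ell M)^{1/2}+CM^{3/2}$, hence $\ell M\le C(K^4+M^{3/2})$. By
the definition of $\ell$, this reads $M^2\le C(K^6+K^2M^{3/2})$. Thus
$M\le C(K^3+K^4)\le C(K^2+K^4)$. \QED

\medskip\noindent{\bf Proof of Theorem~\ref{bound}.}
Estimate \eqref{unif} is contained in \eqref{unif1}. To construct a solution,
replace $U$ by $U_n=U(\cdot+1/n)$, which satisfies \eqref{Kdef} and lies in
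$L^\infty(0,\infty;L^4)$. Galerkin's method, with the energy estimate in the
proof of Lemma~\ref{loglem} for $B=U_n$, gives a global solution $w_n$ with
$w_n(0)=0$. The bounds \eqref{unif1}, \eqref{neg} are uniform in $n$, and
$\partial_tw_n$ is bounded in $L^2(s,T;V')$ for $0<s<T$. By the Aubin-Lions
lemma, a subsequence converges locally in $L^2$, in space and time, to a
solution $w$ of \eqref{weak}. It is bounded in $H$ and satisfies
$|\la w(t),\varphi\ra|\le C(K^2+K^4)t^{1/2}\|\nabla\varphi\|$, so that
$w(t)\rightharpoonup0$ as $t\to0$.

Assume now \eqref{KYcond} with $\epsilon\le1$. Cutting $u_0$ at a large
height and applying $P$, we write $u_0=a_0+b_0$ with
$\|a_0\|_{2,\infty}\le C\epsilon$ and $b_0\in L^4_\sigma(\Omega)$. Choose $T$
such that $T^{1/4}\|b_0\|_4\le\epsilon$. Then
$\|U(t)\|_4\le C\epsilon t^{-1/4}$ on $(0,T]$, and Lemma~\ref{loglem} holds
there with $K=C\epsilon$: in its proof, split only $S(s)a_0$ and add
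$S(s)b_0$ to $b$. Hence \eqref{unif1} holds on $(0,T]$ with $K=C\epsilon$,
and $\int_{t/2}^t\|u\|_4^4\dd s\le C\epsilon^4$. If $\epsilon$ is small,
\eqref{L4} with a suitable $s\in[t/2,t]$ yields
\begin{equation}\label{smalltime}
 \sup_{0<t\le T}t^{1/4}\|u(t)\|_4\le C\epsilon .
\end{equation}
By \eqref{duhamel} with $s=0$ and \eqref{Sdiv}, the distance $d$ between two
solutions in this norm satisfies $d\le C\epsilon d$. They coincide on
$(0,T]$, hence for all times. Finally, \eqref{unif} and \eqref{smalltime}
place $u$ in the uniqueness class of \cite{KY}, where
$\|u(t)\|_{2,\infty}+t^{1/4}\|u(t)\|_4$ is bounded on bounded time intervals.
\QED

\section{A Liouville theorem in the whole plane}\label{sec4}

In this section all functions are defined on $\R^2$. Let
$\Theta_*(t)=\Theta(t-1)$ and $\Xi_*(t)=\Xi(t-1)$ be the velocity and the
vorticity of the vortex issued from the Dirac mass $\delta_0$. We need two
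results of Gallay and Wayne.

\begin{itemize}
\item[(A)] {\em A solution $\omega\in C^0((0,T);L^1\cap L^\infty)$ of the
vorticity equation which is bounded in $L^1$ and converges weakly to
$\alpha\delta_0$ as $t\to0$ is equal to $\alpha\Xi_*$}
\cite[Proposition~1.3]{GW}.
\item[(B)] {\em Let $X=L^2(\R^2,e^{|\xi|^2/4}\D\xi)$, and let $X_1$ be the
subspace of functions with zero mean and zero first moments. In the variables
$\zeta(x,t)=t^{-1}W(x/\sqrt t,\log t)$, the vorticity equation linearized at
$\alpha\Xi_*$ defines a semigroup on $X_1$ whose norm at time $\tau$ is at
most $e^{-\tau}$, for every $\alpha\in\R$} (\cite[Section~4]{GW}; see
\cite[Corollary~4.4]{Ga1} for this formulation).
\end{itemize}

Let $\DD$ be the space of smooth solenoidal fields with compact support in
$\R^2\setminus\{0\}$. It is dense in $L^2_\sigma(\R^2)\cap H^1$. Indeed, it
suffices to approximate $\nabla^\perp\psi$ with $\psi\in C_c^\infty(\R^2)$.
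Let $\theta_\varepsilon$ be a fixed smooth function of
$\log|x|/\log\varepsilon$, equal to $0$ for $|x|\le\varepsilon^2$ and to $1$
for $|x|\ge\varepsilon$. Then
$|\nabla^k\theta_\varepsilon|\le C|x|^{-k}|\log\varepsilon|^{-1}$ for
$k=1,2$, and $\nabla^\perp(\theta_\varepsilon(\psi-\psi(0)))\in\DD$ differs
from $\nabla^\perp\psi$ by $\OO(|\log\varepsilon|^{-1/2})$ in $H^1$.

\begin{lem}\label{compact}
Assume that, for every $s\in(0,1)$, the sequence $z_n$ is bounded in
$C^0([s,1];L^2_\sigma(\R^2))\cap L^2(s,1;H^1)$, and $\la z_n,\varphi\ra$ is
equicontinuous on $[s,1]$ for each $\varphi\in\DD$. Then a subsequence
converges to a weakly continuous limit, weakly in $L^2$ for every
$t\in(0,1]$, and strongly in $L^2((s,1)\times B_R)$ for all $s,R$.
\end{lem}

\noindent{\bf Proof.} The weak convergence follows from Ascoli's theorem and
the density of $\DD$. It implies convergence in $L^2(s,1;H^{-1}(B_R))$, and
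we interpolate with the bound in $L^2(s,1;H^1)$. \QED

\medskip
The next statement covers the nonlinear and the linearized equations at once.

\begin{prop}\label{liouville}
Let $\alpha\in\R$, and let $(\kappa,\beta)=(1,0)$ or $(0,\frac12)$. Let
$z:(0,1]\to L^2_\sigma(\R^2)$ be weakly continuous, with
$\|z(t)\|\le Mt^{-\beta}$ and $z\in L^2(s,1;H^1)$ for all $s>0$. Set
$F=\alpha(\Theta_*\otimes z+z\otimes\Theta_*)+\kappa z\otimes z$, and assume
that
\begin{equation}\label{zeq}
 \frac{\D}{\D t}\la z,\varphi\ra=\la z,\Delta\varphi\ra+\la F,\nabla\varphi\ra,
 \qquad\lim_{t\to0}\la z(t),\varphi\ra=0,\qquad\hbox{for all }\varphi\in\DD .
\end{equation}
If $\kappa=1$, then $z=0$. If $\kappa=0$, then $z=b\cdot\nabla\Theta_*$ for
some $b\in\R^2$.
\end{prop}

\noindent{\bf Proof.} The hypotheses are preserved by the scaling
$z\mapsto\lambda^{1+2\beta}z(\lambda x,\lambda^2t)$, $\lambda\le1$. It is
thus enough to prove scale-invariant bounds at $t=1$, with constants depending
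only on $M$ and $\alpha$.

\medskip\noindent{\em Step 1: The integral equation.}
By density, the differential equation in \eqref{zeq} holds for all solenoidal
$\varphi\in H^1$. The energy estimate and the usual smoothing estimates on
the time interval $[\frac12,1]$, followed by scaling, give
\begin{equation}\label{smooth}
 \|\nabla^kz(t)\|_p\le C_kt^{-\beta-\frac{k+1}2+\frac1p}\quad
 (k\ge0,\ 2\le p\le\infty),\qquad\|F(t)\|_{4/3}\le Ct^{-\beta-\frac14}.
\end{equation}
Let $P_0$ be the Leray-Hopf projection in $\R^2$. The kernel $\Gamma(t)$ of
$e^{t\Delta}P_0\div$ satisfies $|\Gamma(x,t)|\le C(|x|+\sqrt t)^{-3}$. The
field $z^\flat(t)=-\int_0^t\Gamma(t-s)*F(s)\dd s$ therefore obeys
$\|z^\flat(t)\|\le Ct^{-\beta}$, and $\la z^\flat(t),\varphi\ra\to0$ as
$t\to0$ for $\varphi\in\DD$. The difference $z-z^\flat$ solves the heat
equation and lies in $L^1(0,1;L^2)$, so it has an initial value in $H^{-2}$.
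By \eqref{zeq}, the curl of this initial value is supported at the origin.
Hence $z-z^\flat$ is a finite linear combination of spatial derivatives of
$\Theta_*$. Now $\Theta_*\notin L^2$, and a nonzero combination of derivatives
of order $k\ge1$ has $L^2$ norm $ct^{-k/2}$ with $c>0$. Thus $z=z^\flat$ if
$\kappa=1$, and $z=z^\flat+b\cdot\nabla\Theta_*$ if $\kappa=0$. In the latter
case we subtract $b\cdot\nabla\Theta_*$ from $z$, which does not change
$z^\flat$ because of \eqref{cancel}. We may thus assume that
\begin{equation}\label{zint}
 z(t)=-\int_0^t\Gamma(t-s)*F(s)\dd s ,
\end{equation}
and we have to show that $z=0$.

\medskip\noindent{\em Step 2: A first decay estimate.} We claim that
\begin{equation}\label{decay}
 |z(x,t)|\le Ct^{-\beta-\frac12}\bigl(1+|x|/\sqrt t\bigr)^{-\gamma}
\end{equation}
for $\gamma=1/4$. Let $t=1$ and $|x|=R\ge2$. By \eqref{smooth},
\begin{equation}\label{inner}
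 \int_0^1\|F(s)\|_{L^1(B_{R/2})}\dd s\le CR^{1/2},
\end{equation}
so $F{\bf1}_{B_{R/2}}$ contributes $\OO(R^{-5/2})$ to $z(x,1)$ in
\eqref{zint}. If $\kappa=0$, the rest of $F$ is bounded in $L^4$ by
$CR^{-1}s^{-3/4}$. Since $\|\Gamma(1-s)\|_{4/3}\le C(1-s)^{-3/4}$, it
contributes $\OO(R^{-1})$, and the claim follows.

If $\kappa=1$, we use a local energy estimate. Let $\theta$ be a cut-off
function at scale $R$, equal to $0$ on $B_{R/4}$ and to $1$ outside
$B_{R/2}$. The pressure $\Pi$ associated with $z$ satisfies
$\|\Pi\|\le C\|F\|\le Ct^{-1/2}$, and
\[
 \frac12\frac{\D}{\D t}\|\theta z\|^2+\|\theta\nabla z\|^2
 =\int\Bigl\{\frac{|z|^2}2\Delta\theta^2
 +\Bigl(\frac{|z|^2}2(\alpha\Theta_*+z)+\Pi z\Bigr)\cdot\nabla\theta^2
 -\alpha\theta^2z\cdot(z\cdot\nabla)\Theta_*\Bigr\}\dd x .
\]
By \eqref{smooth} and the bound $|\nabla\Theta_*|\le C|x|^{-2}$, the
right-hand side is at most $CR^{-1}t^{-1/2}$. Hence
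$\int_0^1\|\theta\nabla z\|^2\dd t<\infty$, and
$s_n\|\theta\nabla z(s_n)\|^2\to0$ along some sequence $s_n\to0$. Moreover
\eqref{zint} gives $\|z(s)\|_{\dot H^{-1}}\le Cs^{1/2}$, so that
\[
 \|\theta z(s_n)\|^2\le Cs_n^{1/2}\|\nabla(\theta^2z(s_n))\|\longrightarrow0 .
\]
Integrating the local energy identity over $(s_n,1)$, we obtain
$\|\theta z(1)\|^2\le C/R$. The inequality
$\|f\|_\infty^2\le C\|f\|\|\nabla f\|_\infty$ for $f=\theta z(1)$ now proves
the claim.

\medskip\noindent{\em Step 3: Localization of the vorticity.}
If \eqref{decay} holds for some $\gamma\ge1/4$, then in both cases
$|F(y,s)|\le Cs^{-7/8}R^{-\gamma-1/4}$ for $|y|\ge R/2$ and $s\le1$. As
$\|\Gamma(1-s)\|_1\le C(1-s)^{-1/2}$, it follows from \eqref{zint} and
\eqref{inner} that \eqref{decay} holds with the exponent
$\min(\gamma+\frac14,\frac52)$. After finitely many steps we reach
$\gamma=5/2$. In turn this gives $|F(y,s)|\le CR^{-7/2}$ for $|y|\ge R/2$.

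The vorticity $\zeta=\curl z$ satisfies
$\zeta(1)=-\int_0^1\curl\div e^{(1-s)\Delta}F(s)\dd s$. We evaluate this at
$|x|=R$. The times $s>1-R^{-7}$ contribute $\OO(R^{-7/2})$, because
$\nabla F$ is bounded there. For the other times, the region $|y|\ge R/2$
contributes $\OO(R^{-7/2}\log R)$, and the region $|y|<R/2$ contributes
$\OO(R^{-4}R^{1/2})$ by \eqref{inner}. Therefore
\begin{equation}\label{zeta}
 |\zeta(x,t)|\le Ct^{-\beta-1}\bigl(1+|x|/\sqrt t\bigr)^{-13/4}.
\end{equation}
Since $z$ is solenoidal and $\OO(|x|^{-5/2})$, integration by parts shows that
$\int z\dd x=0$, and then that $\int\zeta\dd x=\int x_j\zeta\dd x=0$.

\medskip\noindent{\em Step 4: Conclusion.}
If $\kappa=1$, then $\omega=\alpha\Xi_*+\zeta$ satisfies the assumptions of
(A), by \eqref{smooth}, \eqref{zeta} and the vanishing of the mean of
$\zeta$. Hence $z=0$.

If $\kappa=0$, we have
$\partial_t\zeta+\alpha\Theta_*\cdot\nabla\zeta-\Delta\zeta
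=-\alpha z\cdot\nabla\Xi_*$. The radial functions
\[
 h_1=t^{-3/2}e^{-|x|^2/(5t)},\qquad h_2=t^{1/16}|x|^{-13/4}
\]
are annihilated by $\Theta_*\cdot\nabla$, and for $|x|\ge13\sqrt t$ they
satisfy
\[
 (\partial_t-\Delta)h_1=\Bigl(\frac{|x|^2}{25t}-\frac7{10}\Bigr)\frac{h_1}t
 \ge\frac{h_1}t,\qquad
 (\partial_t-\Delta)h_2=\Bigl(\frac1t-\frac{169}{|x|^2}\Bigr)\frac{h_2}{16}\ge0 .
\]
Moreover $|z\cdot\nabla\Xi_*|\le Ch_1/t$. By \eqref{zeta}, we have
$|\zeta|\le Ch_1$ for $|x|\le13\sqrt t$, and $|\zeta|\le Ct^{1/16}h_2$
everywhere. The maximum principle in $\{|x|\ge13\sqrt t,\ s\le t\le1\}$ gives
$|\zeta|\le Ch_1+Cs^{1/16}h_2$, and letting $s\to0$ we find $|\zeta|\le Ch_1$.
In the variables of (B), $W$ is thus a continuous trajectory in $X_1$, defined
for $\tau\le0$, with $\|W(\tau)\|_X\le Ce^{-\tau/2}$. Hence
$\|W(\tau)\|_X\le Ce^{-(\tau-\sigma)}e^{-\sigma/2}$ for all $\sigma<\tau$, and
letting $\sigma\to-\infty$ we conclude that $W=0$. \QED

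\section{Asymptotic behavior of large solutions}\label{sec5}

From now on, constants may depend on the solution.

\medskip\noindent{\bf Proof of Theorem~\ref{basin}.}
Assume (i). Given $\lambda_n\to\infty$, set
$w_n(x,t)=\lambda_nw(\lambda_nx,\lambda_n^2t)$, and define $U_n$ and $u_n$
likewise. By (i), $U_n\to\alpha\Theta_*$ in $L^4(\R^2)$, uniformly on $[s,1]$
for each $s>0$. The bounds \eqref{unif1}, \eqref{neg} are scale invariant. Any
$\varphi\in\DD$ is supported in $\lambda_n^{-1}\Omega$ for large $n$, and then
\[
 \frac{\D}{\D t}\la w_n,\varphi\ra=\la w_n,\Delta\varphi\ra
 +\la u_n\otimes u_n,\nabla\varphi\ra,\qquad
 |\la w_n(t),\varphi\ra|\le Ct^{1/2}\|\nabla\varphi\| .
\]
As $u_n$ is bounded in $L^4((s,1)\times\R^2)$, Lemma~\ref{compact} applies. In
view of \eqref{cancel}, every limit satisfies the assumptions of
Proposition~\ref{liouville} with $\kappa=1$, and so it vanishes. Thus
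$w_n\to0$ in $L^2((s,1)\times B_R)$ for all $s,R$. Since $|\Theta|\le C/|x|$
and $w$ is bounded in $H$, we deduce that
\begin{equation}\label{localconv}
 \lim_{t\to\infty}\int_{st}^t\|\Theta\otimes w\|^2\dd r=0
 \qquad\hbox{for every }s\in(0,1).
\end{equation}

Next, by \eqref{cancel}, the energy equality takes the form
\[
 \frac12\frac{\D}{\D t}\|w\|^2+\|\nabla w\|^2=\la(w\cdot\nabla)w,U\ra
 +\la U\otimes U-\alpha^2\Theta\otimes\Theta,\nabla w\ra .
\]
Hence
\begin{equation}\label{energy}
 \frac{\D}{\D t}\|w\|^2+\|\nabla w\|^2\le g:=
 2\|U\otimes w\|^2+2\|U\otimes U-\alpha^2\Theta\otimes\Theta\|^2 .
\end{equation}
We have $\|U\otimes w\|\le|\alpha|\|\Theta\otimes w\|
+\|U-\alpha\Theta\|_4\|w\|_4$. So (i), \eqref{unif1} and \eqref{localconv}
show that $\int_{st}^tg\dd r\to0$ for every $s\in(0,1)$. On the other hand,
\eqref{unif1} and \eqref{neg} give $\|\nabla w(t)\|^2\ge c\,t^{-1}\|w(t)\|^4$.
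Suppose that $\|w(t_n)\|^2\ge2\eta>0$ for some sequence $t_n\to\infty$. For
fixed $s$ and large $n$, \eqref{energy} implies that $\|w\|^2\ge\eta$ on
$[st_n,t_n]$, and then that $c\eta^2\log(1/s)\le\sup\|w\|^2+1$. This is false
for small $s$. Therefore, using \eqref{energy} once more,
\begin{equation}\label{wzero}
 \|w(t)\|^2+\int_{t/2}^t\|\nabla w\|^2\dd r\longrightarrow0
 \qquad\hbox{as }t\to\infty .
\end{equation}

In particular $\int_{t/2}^t\|w\|_4^4\dd r\to0$. Fix $\delta\le1/2$ with
$2\delta(K+1)^4\le c_0$. For large $t$, there is $s\in[(1-\delta)t,t]$ such
that $s^{1/4}\|u(s)\|_4\le K+1$, and \eqref{L4} gives
\begin{equation}\label{uL4}
 \|u(t)\|_4\le Ct^{-1/4}\qquad\hbox{for large }t .
\end{equation}
By Duhamel's formula on $[t/2,t]$ and \eqref{Sdiv}, $t^{1/2-1/p}\|w(t)\|_p$ is
then bounded for large $t$, for each $p\in(2,\infty)$. It tends to zero by
interpolation with \eqref{wzero}. Likewise
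$t^{1/2-1/p}\|U-\alpha\Theta\|_p$ is bounded for each $p\in(2,\infty)$, and it
tends to zero by interpolation with (i). This proves (ii).

Conversely, (ii) implies that
$\|u\otimes u-\alpha^2\Theta\otimes\Theta\|=o(t^{-1/2})$. By \eqref{cancel}
and \eqref{Sdiv},
\[
 \|w(t)\|_4\le C\int_0^t(t-s)^{-3/4}
 \|u\otimes u-\alpha^2\Theta\otimes\Theta\|\dd s=o(t^{-1/4}),
\]
and (i) follows. Finally, for data of the form \eqref{init} we have
\begin{equation}\label{Uform}
 U(t)-\alpha u^\chi(t)=S(t)v_0+\alpha\int_0^tS(t-s)R^\chi(s)\dd s .
\end{equation}
By \eqref{Rchi} and \eqref{Sdiv}, the integral is $\OO(t^{1/p-1}\log t)$ in
$L^p$ for $p=2,4$. If $v_0\in H$, then $\|S(t)v_0\|\to0$, hence
$t^{1/4}\|S(t)v_0\|_4\to0$. By Proposition~\ref{Stokes}, the last property
extends to the closure of $H$ in $L^{2,\infty}$. This gives (i). \QED

\section{Estimate of the convergence rate}\label{sec6}

We begin with two lemmas on the Stokes system, which are needed to reach the
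endpoint $q=1$. The first one shows that the leading term of $R^\chi$ is
harmless when the vortex is centered at $x_\Omega$.

\begin{lem}\label{centerlem}
There is a unique $x_\Omega$ for which the stationary Stokes system has a
solution satisfying \eqref{center}. If $x_\Omega=0$, then
$\|S(t)\Delta(\chi x^\perp)\|\le C(1+t)^{-3/4}$.
\end{lem}

\noindent{\bf Proof.} The field $k=\Delta(\chi x^\perp)$ is solenoidal and has
compact support in $\Omega$. By Poincar\'e's inequality and the Riesz theorem,
there is $Y$ in the completion of $V$ for the norm $\|\nabla\cdot\|$ such that
$\la\nabla Y,\nabla\varphi\ra=\la k,\varphi\ra$ for all $\varphi\in V$. Outside
$B_{2\rho}$, $Y$ is a Stokes flow with finite Dirichlet integral. Expanding its
biharmonic stream function in Fourier series, we find
$Y=Y_\infty+\OO(|x|^{-1})$ and $\nabla Y=\OO(|x|^{-2})$, see also
\cite[Chapter~V]{Galdi}. So $Z=\chi x^\perp+Y$ satisfies \eqref{center} with
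$x_\Omega^\perp=-Y_\infty$. The difference of two solutions, with possibly
different centers, is a bounded Stokes flow which vanishes on $\partial\Omega$.
Its gradient and its normalized pressure are $\OO(|x|^{-2})$, so it vanishes by
integration by parts (Stokes' paradox). This proves uniqueness.

Assume that $Y_\infty=0$, and let $L=\sqrt t\ge2\rho$. Cutting off the stream
function of $Y$, normalized to have zero mean on $B_{2L}\setminus B_L$, we get
$Y_L\in V$ with $\|Y_L\|\le C(\log L)^{1/2}$ and $\|\nabla(Y-Y_L)\|\le C/L$.
For $\varphi\in H$,
\[
 \la S(t)k,\varphi\ra=\la Y_L,AS(t)\varphi\ra
 +\la\nabla(Y-Y_L),\nabla S(t)\varphi\ra
 \le Ct^{-1}(\log t)^{1/2}\|\varphi\| ,
\]
and the result follows. \QED

\medskip
The second lemma improves \eqref{Sdiv} by a logarithm for localized forces. A
gain of the same origin appears in the local energy decay estimate of Dan and
Shibata \cite{DS1}.

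\begin{lem}\label{loggain}
Let $G\in L^2(\Omega)^4\cap L^{4/3}(\Omega)^4$ and
$J=\|G\|+\int_\Omega(1+|x|)^{-1}|G|\dd x$. For $t\ge2$,
\[
 \|S(t)P\div G\|\le Ct^{-3/4}\|G\|_{4/3}+\frac{CJ}{t^{1/2}\log t}.
\]
\end{lem}

\noindent{\bf Proof.} Let $\lambda=1/t$, and let $y\in V$ solve
$(\lambda+A)y=P\div G$. Then $\lambda\|y\|^2+\|\nabla y\|^2\le\|G\|^2$, and
$\|S(t)P\div G\|\le t^{-1}\|y\|$ by the spectral theorem. For solenoidal
$\varphi\in H^1(\R^2)^2$, consider the functional
\[
 f(\varphi)=\lambda\la y,\varphi\ra+\la\nabla y+G,\nabla\varphi\ra,
\]
which vanishes on $V$. If $\psi$ is the stream function of $\varphi$ with zero
mean on $B_{2\rho}$, then $\varphi-\nabla^\perp((1-\chi)\psi)\in V$. Hence
$|f(\varphi)|\le C\|G\|\|\varphi\|_{H^1(B_{2\rho})}$. By the Hahn-Banach
theorem, $f$ extends to a distribution with the same bound, so that
\[
 \|f\|_{H^{-1}}+|\hat f(0)|\le C\|G\|,\qquad
 |\hat f(\xi)-\hat f(0)|\le C|\xi|\,\|G\| .
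\]
In $\R^2$ we have $y=y_1+y_2$, where $y_1=(\lambda-\Delta)^{-1}P_0\div G$ and
$y_2=(\lambda-\Delta)^{-1}P_0f$. The first term is the convolution of $G$ with
$\int_0^\infty e^{-\lambda s}\Gamma(s)\dd s$. This kernel is bounded by $C/|x|$
and has $L^{4/3}$ norm at most $Ct^{1/4}$. Using Young's inequality for $y_1$
and Plancherel's theorem for $y_2$, we get
\begin{equation}\label{y12}
 \|y_1\|\le Ct^{1/4}\|G\|_{4/3},\qquad
 \|y_2\|\le Ct^{1/2}|\hat f(0)|+C(\log t)^{1/2}\|G\| .
\end{equation}
Let $\eta$ be a test function with unit integral, supported inside the
obstacle. Then $\int y\eta\dd x=0$ and $|\int y_1\eta\dd x|\le CJ$. The symbol
of $P_0$ has angular average $\frac12{\rm Id}$, hence
\[
 \int y_2\eta\dd x=\frac1{4\pi^2}\int
 \frac{P_0(\xi)\hat f(\xi)\hat\eta(-\xi)}{\lambda+|\xi|^2}\dd\xi
 =\frac{\log t}{8\pi}\,\hat f(0)+\OO(\|G\|).
\]
It follows that $|\hat f(0)|\le CJ/\log t$, and we conclude by \eqref{y12}.
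\QED

\medskip
Let now $u$ be as in Theorem~\ref{main}. We move the origin to $x_\Omega$ and
choose $\rho,\chi$ accordingly. The assumption on $v_0$ is preserved. Indeed,
near infinity the difference $D\in H$ of the two truncated vortices is, up to
Gaussian terms, the gradient of the single-valued function
$g=(\arg x-\arg(x-x_\Omega))/2\pi$. Extending $g$ smoothly, we have
$\nabla g\in L^2$ and $D=P(D-\nabla g)$, with $D-\nabla g\in L^1\cap L^2$.

Set $v=u-\alpha u^\chi$. By Theorem~\ref{basin} and \eqref{Uform}, $v$ is
bounded in $H$ and $\|v(t)\|\to0$. In view of \eqref{cancel},
\begin{equation}\label{vint}
 v(t)=S(t)v_0+\int_0^tS(t-s)\Bigl\{\alpha R^\chi
 -\alpha P\div(\Theta\otimes v+v\otimes\Theta)-P\div Q\Bigr\}\dd s ,
\end{equation}
where $Q=v\otimes v-\alpha(1-\chi)(\Theta\otimes v+v\otimes\Theta)$.

\begin{lem}\label{gradlem}
For large $t$, we have
$\|\nabla v(t)\|\le Ct^{-1/2}\sup_{[t/2,t]}\|v\|+Ct^{-1}$.
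\end{lem}

\noindent{\bf Proof.} Let $s=(1-\delta)t$ with $\delta\le1/2$. For
$r\in[s,t]$,
\[
 v(r)=S(r-s)v(s)+\int_s^rS(r-r')\Bigl\{\alpha R^\chi-P(u\cdot\nabla)v
 -\alpha P(v\cdot\nabla)u^\chi\Bigr\}\dd r' .
\]
By \eqref{Rchi}, $R^\chi=A^{1/2}g$ with $\|g\|+t\|\partial_rg\|\le C/t$ on
$[s,t]$. Applying $A^{1/2}$ to the contribution of $R^\chi$ and integrating by
parts in time, we obtain
$g(r)-S(r-s)g(s)-\int_s^rS(r-r')\partial_rg(r')\dd r'=\OO(1/t)$. For the last
two terms we use the $L^{4/3}$--$L^2$ gradient estimate of
Proposition~\ref{Stokes}, together with \eqref{uL4} and the bound
$\|\nabla u^\chi\|_4\le Ct^{-3/4}$. The finite quantity
$m=\sup_{s<r\le t}(r-s)^{1/2}\|\nabla v(r)\|$ thus satisfies
\[
 m\le C\sup_{[s,t]}\|v\|+Ct^{-1/2}+C\delta^{1/4}m .
\]
We conclude by fixing $\delta$ small enough. \QED

\medskip
This already proves Theorem~\ref{main} for $q=2$. We now assume that
$0<\mu\le1/2$, and we set
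\[
 N(t)=1+\sup_{0<s\le t}s^\mu\|v(s)\|,\qquad
 d(t)=\min_{b\in\R^2}\bigl\|(1+|x|^2/t)^{-1/8}
 \bigl(v(t)-b\cdot\nabla\Theta(t)\bigr)\bigr\|_{L^2(\R^2)} .
\]
Note that $t^{-\mu}N(t)\to0$, and that
$\|\nabla v(t)\|\le CN(t)t^{-\mu-1/2}$ for large $t$.

\begin{lem}\label{dlem}
As $t\to\infty$, we have $d(t)=o(t^{-\mu}N(t))$.
\end{lem}

\noindent{\bf Proof.} Given $\lambda_n\to\infty$, let
$\varepsilon_n=\lambda_n^{-2\mu}N(\lambda_n^2)\to0$ and
$v_n(x,t)=\varepsilon_n^{-1}\lambda_nv(\lambda_nx,\lambda_n^2t)$. For $t\le1$
we have $\|v_n(t)\|\le t^{-\mu}\le t^{-1/2}$, and
$\|\nabla v_n(t)\|\le Ct^{-1}$ if $\lambda_n^2t$ is large. Let
$\Theta_n(t)=\Theta_*(t+\lambda_n^{-2})$. For $\varphi\in\DD$ and large $n$,
\[
 \la v_n(t),\varphi\ra=\la v_n(0),\varphi\ra+\int_0^t\Bigl\{\la v_n,\Delta\varphi\ra
 +\la\alpha(\Theta_n\otimes v_n+v_n\otimes\Theta_n)
 +\varepsilon_nv_n\otimes v_n,\nabla\varphi\ra\Bigr\}\dd s .
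\]
Since $\varepsilon_n\|v_n\|$ is bounded, and $\Theta_n$ is bounded on the
support of $\varphi$, the integrand is at most $C_\varphi s^{-1/2}$ in absolute
value. If $\varphi$ vanishes on $B_r$ and $1/q+1/q'=1$, then
\[
 |\la v_n(0),\varphi\ra|
 =\varepsilon_n^{-1}\lambda_n^{-1}|\la f,\varphi(\cdot/\lambda_n)\ra|
 \le\|f\|_{L^q(|x|\ge r\lambda_n)}\|\varphi\|_{q'}\longrightarrow0 .
\]
Lemma~\ref{compact} and Proposition~\ref{liouville} with $\kappa=0$ show that,
along a subsequence, $v_n(1)\rightharpoonup b\cdot\nabla\Theta_*(1)$ in $L^2$
for some $b\in\R^2$. As $v_n(1)$ is bounded in $H^1$, the convergence becomes
strong after multiplication by $(1+|x|^2)^{-1/8}$. Thus
$d(\lambda_n^2)/\varepsilon_n\to0$ along that subsequence, which proves the
lemma. \QED

\medskip\noindent{\bf Proof of Theorem~\ref{main}.}
It is enough to show that
\begin{equation}\label{goal}
 \|v(t)\|=o(t^{-\mu}N(t))\qquad\hbox{as }t\to\infty .
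\end{equation}
Indeed, \eqref{goal} gives $N(t)\le N(T)+N(t)/2$ for $t\ge T$ if $T$ is large.
So $N$ is bounded and $\|v(t)\|=o(t^{-\mu})$. Estimates \eqref{main1} and
\eqref{main2} then follow from Lemma~\ref{gradlem} and \eqref{Rchi}. We examine
the four terms in \eqref{vint}.

By duality, Proposition~\ref{Stokes} gives
$\|S(t)Pf\|\le Ct^{-\mu}\|f\|_q$, including for $q=1$. For test functions $f$
the left-hand side is $o(t^{-1/2})$ by \eqref{Sdiv}. Hence
$\|S(t)v_0\|=o(t^{-\mu})$ by density.

We decompose $R^\chi$ as in \eqref{Rchi}. The leading part contributes
$\OO(t^{-3/4}\log t)$ by Lemma~\ref{centerlem}, and the remainder contributes
$o(t^{-1/2})$ by \eqref{forcing}.

In the last two terms, any bounded time interval contributes $o(t^{-1/2})$, by
\eqref{unif1} and \eqref{forcing}. For large $s$,
\[
 \|Q(s)\|\le C\|v(s)\|\bigl(\|\nabla v(s)\|+s^{-1}\bigr)
 =o\bigl(N(s)s^{-\mu-1/2}\bigr).
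\]
If $\mu<1/2$, the contribution of $Q$ is thus $o(t^{-\mu}N(t))$, by
\eqref{Sdiv}. We treat the case $\mu=1/2$ after the others, so that the theorem
is available for $\mu=3/8$. It gives $\|Q(s)\|=\OO(s^{-5/4})$, and
\eqref{forcing} applies.

There remains the linear term. By \eqref{cancel}, we may replace $v(s)$ in it
by $\tilde v=v(s)-b\cdot\nabla\Theta(s)$, where $b$ achieves the minimum $d(s)$.
Let $G=\Theta\otimes\tilde v+\tilde v\otimes\Theta$ and $s\ge1$. Since
$|\Theta(x,s)|\le C|x|/(s+|x|^2)$, H\"older's inequality gives
\[
 \|G\|+s^{-1/4}\|G\|_{4/3}+\int\frac{|G|}{|x|}\dd x\le Cs^{-1/2}d(s).
\]
We use Lemma~\ref{loggain} for $s\le t/2$ and \eqref{Sdiv} for $s\ge t/2$. With
$\eta(s)=s^\mu d(s)/N(s)$, the contribution of $[1,t]$ is at most
\[
 \frac{CN(t)}{t^{1/2}}\int_1^{t/2}
 \Bigl\{\Bigl(\frac st\Bigr)^{1/4}+\frac1{\log t}\Bigr\}
 \frac{\eta(s)}{s^{\mu+1/2}}\dd s
 +CN(t)\int_{t/2}^t\frac{\eta(s)}{(t-s)^{1/2}s^{\mu+1/2}}\dd s .
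\]
By Lemma~\ref{dlem}, the bounded function $\eta$ tends to zero. This expression
is therefore $o(t^{-\mu}N(t))$ for every $\mu\le1/2$, and \eqref{goal} is
proved. \QED

\section{Appendix: Proof of Proposition~\ref{vorticity}}

The field $u_0$ is obtained from $\omega_0$ by the Biot-Savart law in $\R^2$,
which maps $L^1$ continuously into $L^{2,\infty}$. The function
$\omega_0-\alpha\curl u^\chi(0)$ is a limit in $L^1$ of test functions with
zero mean, and these have velocity fields in $L^2$. Restricting to $\Omega$ and
applying $P$, we see that $u_0-\alpha u^\chi(0)$ lies in the closure of $H$ in
$L^{2,\infty}$. So Theorem~\ref{basin} applies. Moreover \eqref{KYcond} holds
for all $\epsilon>0$, hence the solution is unique and \eqref{smalltime} holds
with $\epsilon$ as small as we wish, for a suitable $T\le1$. Let
$\omega=\curl u$.

\medskip\noindent{\em Step 1: The vorticity remains integrable.}
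By interpolation, $\|u(t)\|_3\le Ct^{-1/6}$ on $(0,T]$. We apply
\eqref{duhamel} on $[t/2,t]$, with the bound
$\|(u\cdot\nabla)u\|_{12/7}\le\|u\|_4\|\nabla u\|_3$, and we absorb the
nonlinear term by \eqref{smalltime}. This gives
$\|\nabla u(t)\|_3\le Ct^{-2/3}$ on $(0,T]$. The function
$\tilde\omega=\chi\omega$ solves in $\R^2$
\[
 \partial_t\tilde\omega-\Delta\tilde\omega+\div(u\tilde\omega)=g_0+\div g_1,
 \qquad g_0=\omega(u\cdot\nabla\chi+\Delta\chi),\qquad g_1=-2\omega\nabla\chi ,
\]
with initial value $\chi\omega_0$. In $L^1\cap L^{4/3}$ we have
$g_0=\OO(t^{-11/12})$ and $g_1=\OO(t^{-2/3})$. Write Duhamel's formula as
$\tilde\omega=\phi+B\tilde\omega$, where
$B\zeta=-\int_0^te^{(t-s)\Delta}\div(u\zeta)\dd s$, and let
$[\zeta]_p=\sup_{(0,T]}t^{1-1/p}\|\zeta(t)\|_p$. By \eqref{smalltime},
$[B\zeta]_p\le C\epsilon[\zeta]_p$ for $p=3$ and $p=4/3$. Since
$[\tilde\omega]_3<\infty$, we have $\tilde\omega=\sum_{k\ge0}B^k\phi$. Since
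$[\phi]_{4/3}<\infty$, it follows that $[\tilde\omega]_{4/3}<\infty$. Then
$\|u\tilde\omega\|_1\le Ct^{-1/2}$, and Duhamel's formula shows that
$\tilde\omega$ is locally bounded in $L^1$ on $(0,T]$. On compact subsets of
$(0,\infty)$, the norms $\|u\|_4$ and $\|\omega\|_3$ are bounded, so the
argument can be repeated on intervals of fixed length. Thus
$m(t)=\|\omega(t)\|_1$ is locally bounded on $(0,\infty)$.

\medskip\noindent{\em Step 2: Convergence in parabolic regions.}
Let $L=\sqrt t\ge2\rho$. The field $U(t)$ solves the stationary Stokes system
with force $-\partial_tU$, and $\|U\|_4+t\|\partial_tU\|_4\le Ct^{-1/4}$. We
claim that
\begin{equation}\label{gradU}
 \|\nabla U(t)\|_{L^2(B_L)}\le Ct^{-1/2},\qquad
 \|\nabla U(t)\|_{L^4(\R^2\setminus B_L)}\le Ct^{-3/4}.
\end{equation}
The second bound is the interior estimate for the Stokes system, summed over
disks of radius $L/4$. For the first one we test the system with
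$\nabla^\perp(\theta^4\psi)\in V$, where $\theta$ is a cut-off function equal
to $1$ on $B_L$ and supported in $B_{2L}$, and $\psi$ is the stream function of
$U$ with zero mean on $B_{2L}\setminus B_L$. Since $U$ and $t\partial_tU$ are
bounded in $L^2(B_{2L})$, we find
$\|\theta^2\nabla U\|^2\le CL^{-1}\|\theta^2\nabla U\|+Ct^{-1}$, which proves
the claim.

By \eqref{uL4} and \eqref{gradU}, $(u\cdot\nabla)U$ is the sum of a term
$\OO(t^{-3/4})$ in $L^{4/3}$ and a term $\OO(t^{-1})$ in $L^2$. The argument of
Lemma~\ref{gradlem}, applied to the equation
$\partial_tw+Aw+P(u\cdot\nabla)w=-P(u\cdot\nabla)U$, then gives
$\|\nabla w(t)\|\le Ct^{-1/2}$ for large $t$.

Set $u_\lambda=\lambda u(\lambda x,\lambda^2t)$ and
$\omega_\lambda=\curl u_\lambda$. For $t\in[\frac12,1]$ and large $\lambda$, we
have shown that $u_\lambda$ is bounded in $L^4(\R^2)$ and that $\omega_\lambda$
is bounded in $L^2$ on all unit disks. By the interior estimates for
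$\partial_t\omega+u\cdot\nabla\omega=\Delta\omega$, the functions
$\omega_\lambda(1)$ are uniformly bounded and uniformly H\"older continuous on
$\{|x|\ge r\}$ as $\lambda\to\infty$, for each $r>0$. Hence $u_\lambda(1)$ is
bounded on $\{|x|\ge1\}$, that is, $|u(x,t)|\le Ct^{-1/2}$ for $|x|\ge\sqrt t$
and large $t$. By (ii), $\omega_\lambda(1)\to\alpha\Xi_*(1)$ in the sense of
distributions. The convergence is thus locally uniform away from the origin,
and with the $L^2$ bound near the origin we obtain
\begin{equation}\label{L1loc}
 \lim_{t\to\infty}\int_{|x|\le R\sqrt t}|\omega(t)-\alpha\Xi(t)|\dd x=0
 \qquad\hbox{for every }R>0 .
\end{equation}

\medskip\noindent{\em Step 3: No vorticity escapes to infinity} (compare
\cite{Ga2}). Fix $t_0\ge4\rho^2$ large, and let $t\ge t_0$ and $R\ge1$. Let
$\theta$ be a cut-off function at scale $L=R\sqrt t$, equal to $0$ on $B_L$ and
to $1$ outside $B_{2L}$. Kato's inequality
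$\partial_s|\omega|+\div(u|\omega|)\le\Delta|\omega|$ and Step~1 give, for
$s\in[t_0,t]$,
\[
 \frac{\D}{\D s}\int\theta|\omega|\dd x\le C\bigl(s^{-1/2}L^{-1}+L^{-2}\bigr)m(s).
\]
Therefore, with $C$ independent of $R$ and $t$,
\begin{equation}\label{tail}
 \int_{|x|\ge2R\sqrt t}|\omega(t)|\dd x\le
 \int_{|x|\ge R\sqrt t}|\omega(t_0)|\dd x+\frac CR\sup_{[t_0,t]}m .
\end{equation}
Taking $R\ge2C$ and using \eqref{L1loc}, we first deduce that $m$ is bounded on
$[t_0,\infty)$. We then let $t\to\infty$ and $R\to\infty$, in this order, in
\eqref{L1loc} and \eqref{tail}. This shows that
$\|\omega(t)-\alpha\Xi(t)\|_1\to0$. \QED

\end{document}
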